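\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\detp}{{\det}'}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\title{Spectral density asymptotics for polynomials in GUE matrices in the exponentially small region}
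\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For an arbitrary self-adjoint polynomial in independent GUE matrices, the large $N$ form of the eigenvalue density is obtained up to a factor $1+o(1)$, at all but finitely many points outside the limiting spectrum. The decay is governed by those solutions of the matrix Dyson equation which differ from the physical solution by a definite matrix. The rate is a difference of actions, and in the nondegenerate case the prefactor is a ratio of three explicit determinants. For polynomials which are not composite, the right tail of the largest eigenvalue is found to the same precision. The results hold too for irreducible Gaussian Kronecker matrices. A sum of squares is worked out in detail, and shows a transition at which the power of $N$ in the prefactor changes.
\end{abstract}

\section{Introduction}

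Let $X$ be an $N\times N$ matrix from the Gaussian unitary ensemble (GUE), with probability density function (PDF) proportional to $e^{-N\Tr X^2/2}$. Its limiting spectrum is $[-2,2]$. Beyond this interval the eigenvalue density, normalized to have integral $N$, is exponentially small, and
\begin{equation}\label{gue}
\rho_N(x)\mathop{\sim}_{N\to\infty}\frac{1}{2\pi(x^2-4)}\exp\Big(-N\int_2^x\sqrt{y^2-4}\,dy\Big),\qquad x>2 .
\end{equation}
This is the case $\beta=2$ of a formula of Forrester \cite{Fo12} for the Gaussian $\beta$-ensemble (see also \cite{NM11}). It sharpens the large deviation estimate \cite{BDG01} for the largest eigenvalue to an asymptotic equality. The derivation in \cite{Fo12} uses the eigenvalue PDF to write the density as a moment of the characteristic polynomial, and evaluates this moment by a Gaussian fluctuation formula.

Much of the present interest in extreme eigenvalues concerns models built from several matrices, for which no eigenvalue PDF is available. Let $X_1,\dots,X_d$ be independent GUE matrices. We consider
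\begin{equation}\label{models}
H_N=p(X_1,\dots,X_d)\qquad\text{or}\qquad H_N=A\otimes 1+\sum_{j=1}^dA_j\otimes X_j .
\end{equation}
Here $p$ is a nonconstant self-adjoint polynomial in noncommuting variables. In the second case, that of a Kronecker matrix, $A$ and $A_j$ are fixed Hermitian matrices and not all $A_j$ vanish. Haagerup and Thorbj{\o}rnsen \cite{HT05} proved that the spectrum of $H_N$ converges to the spectrum $\sigma$ of the same expression in free semicircular variables $s_1,\dots,s_d$. Our purpose is to find what takes the place of (\ref{gue}) for $x\notin\sigma$.

Upper bounds on the probability of an eigenvalue outside $\sigma$ are known in great generality \cite{AEKN19,BBH23,CGH24}. Large deviation principles, which fix the probability up to a factor $e^{o(N)}$, have been proved for matrices with a variance profile \cite{Hu22}, for sums of invariant matrices \cite{GM20} and for classes of Kronecker matrices \cite{GHR25}. In the physics of disordered superconductors, the density of states below the gap has been calculated heuristically from a second solution of the mean field equation \cite{LS00,OSF01}. The answer found below is of that form. We do not know of a published asymptotic equality which covers either of the classes (\ref{models}).

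Some notation is needed to state it. In both cases the eigenvalues of $H_N$ are the points at which a Hermitian pencil
\begin{equation}\label{pencil}
L_x=A_0\otimes1-\sum_{j=1}^dA_j\otimes X_j,\qquad A_0=xE-A,\quad E\ge0,\ E\neq0,
\end{equation}
with $k\times k$ coefficients, is singular. For a Kronecker matrix $E=1$. For a polynomial we use the pencil (\ref{lin}) of the Appendix. We call the pencil \emph{irreducible at $x$} if
\begin{equation}\label{irr}
\dim(A_0\cU+A_1\cU+\dots+A_d\cU)>\dim\cU\quad\text{for all subspaces } 0\ne\cU\subsetneq\C^k .
\end{equation}
This is an open condition on $x$. Near such a point, and for $N$ large, the eigenvalues have a continuous mean density $\rho_N$ (Proposition \ref{exact}).

Put $S(T)=\sum_{j=1}^dA_jTA_j$. The matrix Dyson equation, and the action whose critical points it describes, are
\begin{equation}\label{dyson}
M^{-1}=A_0-S(M),\qquad \cA(M)=\re\tr\Big(A_0M-\frac12MS(M)\Big)-\log|\det M| .
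\end{equation}
From now on $M=M(x)$ denotes the physical solution $({\rm id}\otimes\varphi)(L_x(s)^{-1})$, where $\varphi$ is the trace on the semicircular variables. We say that another Hermitian solution $M_*$ is \emph{admissible} if $M_*-M$ is positive or negative definite. Finally, define linear maps on $\C^{k\times k}$ by
\begin{equation}\label{Hdef}
\cH_{M_1,M_2}(T)=M_1^{-1}TM_2^{-1}-S(T).
\end{equation}

\begin{theorem}\label{T1}
Let $x\notin\sigma$, and let the pencil be irreducible at $x$. If there is no admissible solution, then $\rho_N(x)=0$ for $N$ large. Otherwise the minimum
\begin{equation}\label{rate}
I(x)=\min_{M_*\ {\rm admissible}}\big(\cA(M_*)-\cA(M)\big)
\end{equation}
is attained, and there are $C>0$, a rational $\gamma\ge0$ and an integer $\ell\ge0$ such that
\begin{equation}\label{gen}
\rho_N(x)\mathop{\sim}_{N\to\infty}CN^\gamma(\log N)^\ell e^{-NI(x)} .
\end{equation}
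Suppose that $\cH_{M_*,M_*}$ is invertible for each $M_*$ attaining (\ref{rate}). Then these solutions are finite in number, $\gamma=\ell=0$, and $C$ is the sum over them of
\begin{equation}\label{kappa}
\kappa(M_*)=\frac1{2\pi}\,\frac{\big|\frac{\partial}{\partial y}\det\cH_{M(y),M_*}\big|_{y=x}}{|\det\cH_{M,M}\,\det\cH_{M_*,M_*}|^{1/2}} .
\end{equation}
\end{theorem}

For the GUE itself $k=1$, $M$ and $M_*$ are the two roots of $M+1/M=x$, and we recover (\ref{gue}). The point $x$ may lie in an interior gap of $\sigma$. To the right of $\sigma$ the density determines the tail of the largest eigenvalue.

\begin{theorem}\label{T2}
Let $x>\max\sigma$, let the pencil be irreducible at $x$, and suppose there is an admissible solution. Then $M_*>M$ for each $M_*$ attaining (\ref{rate}), and for some $C'>0$
\begin{equation}\label{tail}
\PP(\lambda_{\max}(H_N)>x)\sim\EE\,\#\{\text{eigenvalues}>x\}\sim C'N^{\gamma-1}(\log N)^\ell e^{-NI(x)} .
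\end{equation}
In the nondegenerate case of Theorem \ref{T1}, $C'=\sum\kappa(M_*)/\tr E(M_*-M)$.
\end{theorem}

For polynomials, irreducibility is hardly a restriction. Call $p$ \emph{composite} if $p=g(q)$, with $g$ a polynomial in one variable of degree at least two.

\begin{corollary}\label{C3}
For every nonconstant self-adjoint $p$ and all but finitely many $x\notin\sigma$, either $\rho_N(x)=0$ for $N$ large, or $\rho_N(x)$ has the form (\ref{gen}). If $p$ is not composite, its pencil is irreducible at all but finitely many $x$, so Theorems \ref{T1} and \ref{T2} apply as they stand.
\end{corollary}

Throughout, $x$ is fixed as $N\to\infty$, and no uniformity up to the edge of $\sigma$ is claimed. In the degenerate case $\gamma$, $\ell$ and $C$ are determined by a finite dimensional Laplace integral, but we have no closed formula for them.

In Section \ref{S2} the density is written as a finite dimensional integral of a second moment of a characteristic polynomial, and the large $N$ form of this moment is computed. The main difficulty is that the minima of the resulting phase have no evident relation to the physical solution $M$, and that the amplitude could vanish at them. Both points are settled in Section \ref{S3}. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S4} and \ref{S5}, and the example $X_1^2+\dots+X_d^2$ is treated in Section \ref{S6}. The Appendix contains the proof of Corollary \ref{C3}.

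\section{The density as a moment of a characteristic polynomial}\label{S2}

\subsection{Exact expressions}

We regard a vector $\psi\in\C^k\otimes\C^N$ as a $k\times N$ matrix. Since the GUE is invariant under transposition, we may write $L_x\psi=A_0\psi-\sum_jA_j\psi X_j$. Sums over $j$ run from $1$ to $d$, and spaces of matrices carry the Euclidean structure $\re\tr T_1^*T_2$.

If $L_x\psi=0$, the Hermitian matrices $\Psi=\psi\psi^*$ and $C_j=\psi X_j\psi^*$ satisfy
\begin{equation}\label{con}
A_0\Psi=\sum_jA_jC_j .
\end{equation}
Let $\cV_x$ be the set of Hermitian solutions $(\Psi,C_1,\dots,C_d)$ of (\ref{con}) with $\Psi>0$ and $\tr\Psi=k$. On this set we use the abbreviations
$$
R=\Psi^{1/2},\qquad B_j=R^{-1}C_jR^{-1},\qquad |B|^2=\sum_j\tr B_j^2,\qquad\Sigma=S(\Psi).
$$

\begin{lemma}\label{L4}
Suppose (\ref{irr}) holds.

(a) If $\Psi>0$ then $S(\Psi)>0$.

(b) If $A_jT=T^\sharp A_j$ for $j=0,1,\dots,d$, then $T$ is a scalar.

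(c) On $\cV_x$, and locally uniformly in $x$, we have
$$
\det\Psi/\det\Sigma\le {\rm const}\cdot\lambda_{\min}(\Psi)(1+|B|^2)^k .
$$
\end{lemma}

\begin{proof}
All three are clear for $k=1$, so let $k\geq2$. A line annihilated by $A_1,\dots,A_d$ would violate (\ref{irr}), which gives (a).

For (b), let $t$ be an eigenvalue of $T$. Every $A_j$ maps the kernel and the range of $T-t$ into the kernel and the range of $T^\sharp-t$ respectively. If $T\ne t$, adding the two instances of (\ref{irr}) gives $k>k$.

For (c), put $S^+(\Psi)=S(\Psi)+A_0\Psi A_0$. From $A_0R=\sum_jA_jRB_j$ we get $A_0\Psi A_0\le|B|^2\Sigma$, and so $S^+(\Psi)\le(1+|B|^2)\Sigma$. By (\ref{irr}) and compactness there is $c>0$ such that, for every orthogonal projection $P$ of rank $1\le r<k$, $S^+(P)$ has at least $r+1$ eigenvalues exceeding $c$. Let $\mu_1\ge\dots\ge\mu_k$ be the eigenvalues of $\Psi$. Then the $(r+1)$-th largest eigenvalue of $S^+(\Psi)$ is at least $c\mu_r$. Since $\mu_1\ge1$, it follows that $\det S^+(\Psi)\ge c^k\det\Psi/\mu_k$.
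\end{proof}

The estimate for $S^+$ is of a kind familiar in operator scaling \cite{Gu04}. Part (b) tells us that the linear map $(\Psi,C)\mapsto A_0\Psi-\sum_jA_jC_j$ has for its range the whole real hyperplane $\im\tr=0$. Indeed, a matrix $Z$ annihilating the range satisfies $ZA_j+A_jZ^*=0$ for $j=0,\dots,d$, and so is an imaginary scalar. Hence $\cV_x$ is an open subset of an affine space of dimension $(d-1)k^2$, or is empty. We give it the measure
\begin{equation}\label{mu}
d\mu=(\det\Psi)^{-(d-1)k}\,\delta\Big(A_0\Psi-\sum_jA_jC_j\Big)\,d\Psi\,dC ,
\end{equation}
where $\delta$ refers to the hyperplane $\im\tr=0$ and $d\Psi$ to the hyperplane $\tr\Psi=k$.

Put $n=N-k$. Given a point of $\cV_x$, let $\langle\,\cdot\,\rangle$ denote the average over
\begin{equation}\label{block}
X_j=\begin{pmatrix}B_j&V_j\\V_j^*&X_j'\end{pmatrix},
\end{equation}
where the $k\times n$ blocks $V_j$ and the $n\times n$ blocks $X'_j$ have their GUE distribution conditioned on $\sum_jA_jRV_j=0$. Then $\psi=(R,0)$ is a null vector of $L_x$. For a self-adjoint operator with a distinguished null vector, $\detp$ is the determinant on the orthogonal complement of that vector.

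\begin{proposition}\label{exact}
Near a point of irreducibility, and for $N$ large, the eigenvalues of $H_N$ have the continuous density
\begin{equation}\label{KR}
\rho_N(x)=c_N\int_{\cV_x}\frac{\tr E\Psi}{k}\Big(\frac{\det\Psi}{\det\Sigma}\Big)^{n}e^{-N|B|^2/2}\,\big\langle(\detp L_x)^2\big\rangle\,d\mu ,
\end{equation}
where
\begin{equation}\label{cN}
c_N=\frac{\pi^{k^2-1}N^{kn}(N/2\pi)^{dk^2/2}}{(2\pi)^{k(k-1)/2}\prod_{i=0}^{k-1}\Gamma(N-i)}\sim\frac{e^{kN}}{2^{k^2}\pi}\Big(\frac N{2\pi}\Big)^{(d-1)k^2/2}.
\end{equation}
\end{proposition}

\begin{proof}
We count eigenvectors, as was done for the real Ginibre ensemble in \cite{EKS94}.

First, almost surely no null vector has rank $r<k$. The column space $\cU$ of such a vector satisfies $A_0\cU\subset\sum_jA_j\cU$, so the latter space has dimension at least $r+1$. The part of $L_x\psi=0$ orthogonal to the row space of $\psi$ therefore imposes at least $2(r+1)(N-r)$ real linear conditions on $X$. But $(x,\psi)$ depends on at most $2r(N-r)+2k^2+1$ real parameters, which is fewer for $N$ large.

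For a unit vector $\psi$, $L_x\psi$ lies in the real hyperplane $\im\langle\psi,\cdot\rangle=0$. At a zero with $\psi$ of rank $k$, the map $(X,\psi)\mapsto L_x\psi$ is a submersion to this hyperplane. To see this, rotate $\psi$ to a multiple of $(R,0)$, for which
\begin{equation}\label{twoblocks}
L_x(R,0)=\Big(A_0R-\sum_jA_jRB_j,\ -\sum_jA_jRV_j\Big).
\end{equation}
The second block is surjective in $V$ by Lemma \ref{L4}(a), and the first was dealt with above. The solutions $(X,x,[\psi])$ of rank $k$ thus form a manifold of the same dimension as the space of $X$. By Sard's theorem almost every $X$ has a discrete fibre, so the eigenvalues in question are almost surely simple.

The Jacobian of $L_x\psi$ with respect to $(x,[\psi])$ is $\langle\psi,E\psi\rangle(\detp L_x)^2$. By the coarea formula,
$$
\rho_N(x)=\int_{\C{\rm P}^{kN-1}}\EE\big[\delta(L_x\psi)\,\langle\psi,E\psi\rangle\,(\detp L_x)^2\big]\,d[\psi],
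$$
with the delta function taken jointly in $(X,\psi)$. By unitary invariance we may use (\ref{twoblocks}). The image of $d[\psi]$ under $\psi\mapsto\psi\psi^*$ is the Wishart measure
$$
\frac{\pi^{kN-1}}{(2\pi)^{k(k-1)/2}\prod_{i=0}^{k-1}\Gamma(N-i)}(\det\Psi)^n\,\delta(\tr\Psi-1)\,d\Psi .
$$
The second block in (\ref{twoblocks}) has density $(N/\pi)^{kn}(\det\Sigma)^{-n}$ at zero, and $B$ has density $(N/2\pi)^{dk^2/2}e^{-N|B|^2/2}$. We have $dB=(\det\Psi)^{-dk}dC$, while multiplying the first block by $R$ gives a factor $(\det\Psi)^k$. On rescaling to $\tr\Psi=k$ the powers of $k$ in the measure cancel, and (\ref{KR}) results.

By Lemma \ref{L4}(c), for $N$ large the integrand, including the factor in (\ref{mu}), tends to zero as $\Psi$ becomes singular and has Gaussian decay in $C$. This gives the continuity. The second part of (\ref{cN}) is Stirling's formula.
\end{proof}

\subsection{Large $N$ form of the moment}

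From here on $x\notin\sigma$. Define the positivity preserving map $\cT(T)=MS(T)M$, and let $\Lambda(x)=(\tr\otimes\varphi)\log|L_x(s)|$. We realize $s_j$ on the full Fock space, with vacuum $\Omega$ and orthonormal basis $e_w$ indexed by words.

\begin{lemma}\label{L6}
The matrix $M$ solves (\ref{dyson}), the spectral radius of $\cT$ is less than $1$, and
\begin{align}
L_x(s)^{-1}(1\otimes\Omega)&=\sum_wMA_{w_1}M\cdots A_{w_r}M\otimes e_w ,\label{fock}\\
\Lambda(x)&=\cA(M)-k=\tfrac12\tr MS(M)-\log|\det M| .\label{pot}
\end{align}
\end{lemma}

\begin{proof}
Replace $A_0$ by $A_0+iy$. The resolvent is analytic in $y\ge0$. The equation $(A_0-S(M))M=1$ is standard for $y>0$ \cite{HT05}, and so holds at $y=0$. For large $y$ the series (\ref{fock}) converges, and applying $L_x(s)$ verifies the identity. Each coefficient then continues to $y=0$. The squared norm of (\ref{fock}) is $\sum_r\tr\cT^r(M^2)$, which is therefore finite. Since $M^2>0$, this forces $\cT^r\to0$. Lastly, $\Lambda$ and $\cA(M)-k$ have the same derivative $\re(i\tr M)$ in $y$, and their difference vanishes as $y\to\infty$.
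\end{proof}

For a point of $\cV_x$, define a self-adjoint map on $\C^{k\times k}$, with null vector $R$, by
\begin{equation}\label{F}
F(T)=M^{-1}T-\sum_jA_jTB_j+S\big(MS(TR)\Sigma^{-1}\big)R .
\end{equation}

\begin{proposition}\label{moment}
Locally uniformly in $x\notin\sigma$ and in the point of $\cV_x$,
\begin{equation}\label{amp}
e^{-2N\Lambda(x)}\big\langle(\detp L_x)^2\big\rangle\to\frac{(\det M)^{2k}\,(\detp F)^2}{\det(1-\cT)^2}.
\end{equation}
Moreover the $L^2$ norm of $e^{-2N\Lambda(x)}(\detp L_x)^2$ is bounded by a polynomial in $|B|$, uniformly in $N$ and $\Psi$ and locally uniformly in $x$.
\end{proposition}

\begin{proof}
Let $L'$ be the pencil evaluated at $X'$. By \cite{HT05} there is $\eta>0$ such that, with probability tending to one, $L'$ has no eigenvalue in $[-2\eta,2\eta]$. Choose a smooth $g$ with $g(t)\ge\log|t|$ and equality for $|t|\ge\eta$, and put $G=\Tr g(L')$. As a function of standard Gaussian variables, $G$ has a Lipschitz constant bounded in $N$. So all exponential moments of $G-\EE G$ are bounded.

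According to \cite[\S6]{HT05}, the mean of the normalized trace of a smooth, compactly supported function of a GUE pencil differs from its free value by ${\rm O}(n^{-2})$, the constant being locally uniform in the coefficients. Cutting off $g$ at large $|t|$ makes an exponentially small error. The entries of $X'$ have variance $t/n$ with $t=1-k/N$, which amounts to replacing $S$ by $tS$. Since $M$ is a critical point of $\cA$, we have $\partial_t\Lambda=-\frac12\tr MS(M)$. Thus, by (\ref{pot}),
\begin{equation}\label{mean}
\EE G=N\Lambda(x)+k\log|\det M|+o(1).
\end{equation}

For the fluctuations we use Gaussian interpolation, as in \cite{Ch09}; the covariance of linear statistics in such models was studied in \cite{DMB20}. Let $G^{(r)}$ be $G$ evaluated at a copy of the Gaussian variables having correlation $r$ with the original. Then
\begin{equation}\label{stein}
\EE\big[(G-\EE G)e^{\theta G}\big]=\theta\,\EE\big[Qe^{\theta G}\big],\qquad Q=\int_0^1\nabla G\cdot\nabla G^{(r)}\,dr .
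\end{equation}
The integrand is the bounded quantity $N^{-1}\sum_j\Tr[\tr(A_jg'(L'))\tr(A_jg'(L'^{(r)}))]$, where $\tr$ acts on the $k\times k$ factor. It converges in probability to its free value. By (\ref{fock}) this value is
$$
\sum_{m\ge1}r^{m-1}\sum_{|w|=m}|\tr(MA_{w_1}\cdots MA_{w_m})|^2=\sum_{m\ge1}r^{m-1}\Tr\cT^m .
$$
Hence $Q\to-\log\det(1-\cT)$. Integrating (\ref{stein}) in $\theta$ gives
\begin{equation}\label{var}
\EE e^{2(G-\EE G)}\to\det(1-\cT)^{-2}.
\end{equation}

When $L'$ is invertible, $\detp L_x=\det L'\,\detp F_N$, where $F_N$ is the Schur complement
$$
F_N(T)=A_0T-\sum_jA_jTB_j-\sum_{i,j}A_i\,[L'^{-1}(A_jTV_j)]\,V_i^* .
$$
The columns of $V$ are independent Gaussian vectors, independent of $X'$, and
$$
\langle V_jV_i^*\rangle=\frac nN(\delta_{ij}-RA_j\Sigma^{-1}A_iR).
$$
The normalized partial trace of $L'^{-1}$ tends to $M$. When $\|L'^{-1}\|\le1/\eta$, the entries of $F_N$ have conditional variance ${\rm O}(1/N)$. It follows that $F_N\to F$ in probability.

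It remains to justify taking expectations. The restriction of $L_x$ to $\psi^\perp$ has $L'$ as a principal submatrix of codimension $k^2-1$. By interlacing, their values of $\Tr g$ differ by ${\rm O}(\log(2+\|L_x\|))$. Therefore $|\detp L_x|\le(2+\|L_x\|)^{{\rm O}(1)}e^G$. This gives the stated $L^2$ bound, and then (\ref{mean}) and (\ref{var}) give (\ref{amp}). The argument applies equally along convergent sequences of the parameters, whence the uniformity.
\end{proof}

Substituting in (\ref{KR}), we see that $\rho_N(x)$ is a Laplace integral over $\cV_x$ with the phase
\begin{equation}\label{phase}
\cI(\Psi,C)=\frac12\sum_j\tr(\Psi^{-1}C_j)^2+\log\frac{\det S(\Psi)}{\det\Psi}-k-2\Lambda(x).
\end{equation}
By Lemma \ref{L4}(c) the sublevel sets of $\cI$ in $\cV_x$ are compact.

\section{The minima of the phase}\label{S3}

\begin{proposition}\label{key}
Let $M_*=M+c\Psi$ be admissible, where $\Psi>0$, $\tr\Psi=k$ and $c\ne0$. Then
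\begin{equation}\label{point}
C_j=MA_j\Psi+\Psi A_jM+c\Psi A_j\Psi
\end{equation}
defines a point of $\cV_x$ at which $\cI=\cA(M_*)-\cA(M)$. Every minimum of $\cI$ is of this form. At a minimum, the kernels of $F$ and of $\cH_{M,M_*}$ are one dimensional.
\end{proposition}

The idea is that a second null vector of $F$ would be a second eigenvector, and that mixing it with the first would lower the phase. We carry this out algebraically.

\begin{proof}
The phase is homogeneous of degree zero, so the condition on $\tr\Psi$ can be dropped. Write
$$
C_j=MA_j\Psi+\Psi A_jM+D_j,\qquad\Delta=\Psi-\cT(\Psi).
$$
Using (\ref{dyson}) and (\ref{pot}), the constraint (\ref{con}) and the phase become
\begin{equation}\label{DD}
\Delta=M\sum_jA_jD_j,\qquad
\cI=\frac12\sum_j\tr(\Psi^{-1}D_j)^2+\tr\Psi^{-1}\Delta+\log\det(1-\Psi^{-1}\Delta).
\end{equation}
Note too that for any solution $\cM$ of (\ref{dyson}), and any $\cN$,
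\begin{equation}\label{diff}
\cA(\cM)-\cA(\cM-\cN)=\re\tr\Big(\frac12\cN S(\cN)+\cM^{-1}\cN\Big)+\log|\det(1-\cM^{-1}\cN)| .
\end{equation}
Subtracting the Dyson equations for $M$ and $M_*$ gives $MS(\Psi)=\Psi M_*^{-1}$. The first assertion follows from this, (\ref{DD}) with $D_j=c\Psi A_j\Psi$, and (\ref{diff}) with $\cN=c\Psi$.

\medskip\noindent
\emph{The Lagrange equations.}
Add $2\re\tr\Psi^{-1}Z(A_0\Psi-\sum_jA_jC_j)$ to (\ref{phase}), with a multiplier $Z\in\C^{k\times k}$. Stationarity in $C$ gives $C_j=ZA_j\Psi+\Psi A_jZ^*$. Elimination of $C$ leaves
\begin{equation}\label{lag}
\re\tr(2A_0Z-ZS(Z))-\tr\Sigma Z^*\Psi^{-1}Z+\log\frac{\det\Sigma}{\det\Psi}-k-2\Lambda(x).
\end{equation}
Let $A_j$, $M$ and $S$ act blockwise on block matrices, and for $H$ Hermitian put
\begin{equation}\label{big}
\cM=\begin{pmatrix}Z&\Psi\\H&Z^*\end{pmatrix}.
\end{equation}
Then (\ref{lag}) is the stationary value in $H$ of $\cA(\cM)-2\cA(M)$, attained at $H=Z^*\Psi^{-1}Z-\Sigma^{-1}$. The matrices (\ref{big}) span $\C^{2k\times2k}$ over $\C$. So at a minimum $\cM$ solves the Dyson equation, and $\cI=\cA(\cM)-2\cA(M)$.

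Fix a minimum. The congruence $A_j\mapsto RA_jR$ $(j=0,\dots,d)$, with $\Psi$, $C_j$ and $M$ transformed by the inverse congruence, preserves (\ref{irr}), $\cI$ and the dimensions of the kernels. We may therefore suppose that $\Psi=1$. Then
\begin{equation}\label{F2}
F(T)=M^{-1}T-S(T)Z^*-S(T'),\qquad T':=TZ-MS(T)\Sigma^{-1}.
\end{equation}
It follows that the solutions of
\begin{equation}\label{mixed}
\tau=MS(\tau)\cM,\qquad\tau\in\C^{k\times2k},
\end{equation}
are exactly the pairs $\tau=(T',T)$ with $F(T)=0$. Put $Y=Z-M$. Subtracting the Dyson equations shows that the two block rows $\tau_1=(Y,1)$ and $\tau_2=(H,Y^*)$ of $\cM-M$ are solutions.

\medskip\noindent
\emph{A family of competitors.}
For a solution $\tau=(T',T)$ put $T^\sharp=S(T)\Sigma^{-1}$ and
\begin{align*}
\Gamma&=\sum_j(A_jT-T^\sharp A_j)(A_jT-T^\sharp A_j)^*=S(TT^*)-S(T)\Sigma^{-1}S(T)^*,\\
K&=(1-\cT)^{-1}(M\Gamma M).
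\end{align*}
Then $K\geq0$ by Lemma \ref{L6}, and $\cH_{M,M}(K)=\Gamma$. We claim that
\begin{equation}\label{strict}
\tr K\Gamma>0\quad\text{unless $T$ is a scalar.}
\end{equation}
If $\Gamma=0$ then $A_jT=T^\sharp A_j$ for $j\ge1$, and $0=F(T)=A_0T-T^\sharp A_0$. So $T$ is a scalar by Lemma \ref{L4}(b). If $\Gamma\ne0$, the range $\cU$ of $K$ is nonzero. Since $K\ge\cT(K)$, it is invariant under each $MA_j$, $j\ge1$. It is then also invariant under $MA_0=1+\sum_j(MA_j)^2$. Thus $A_0,\dots,A_d$ all map $\cU$ into $M^{-1}\cU$, and (\ref{irr}) gives $K>0$. This proves (\ref{strict}).

Now define
$$
\widetilde\Psi=TT^*+K,\qquad\widetilde D_j=T'A_jT^*+TA_jT'^*,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
From (\ref{F2}) and (\ref{mixed}),
\begin{equation}\label{feas}
\widetilde\Psi-\cT(\widetilde\Psi)=TT^*-MS(T)\Sigma^{-1}S(T)^*M=M\sum_jA_j\widetilde D_j=\tau\cM^{-1}J\tau^* .
\end{equation}
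So $(\widetilde\Psi,\widetilde D)$ satisfies the constraint. If $\widetilde\Psi>0$, then by (\ref{DD}) and (\ref{diff}) its phase is $\cA(\cM)-\cA(\cM-\cN)$, where $\cN=J\tau^*\widetilde\Psi^{-1}\tau$. Minimality therefore requires
\begin{equation}\label{must}
\cA(\cM-\cN)\le2\cA(M).
\end{equation}

\medskip\noindent
\emph{The matrix $Y$ is a scalar.}
Let $\Gamma$ and $K$ be those of $\tau_2$. For this solution the right hand side of (\ref{feas}) is $M(S(H)Y+S(Y^*)H)$, which equals $H-\cT(H)$ by (\ref{mixed}). Hence $K=H-Y^*Y$.

Take $\tau=\tau_1+\epsilon\tau_2$ with $\epsilon$ real and small. Then $T=1+\epsilon Y^*$, $T'=TY+\epsilon K$ and $\widetilde\Psi=TT^*+\epsilon^2K$. Consequently $T^*\widetilde\Psi^{-1}T=1-\epsilon^2K+{\rm O}(\epsilon^3)$, and
$$
\cM-\cN-M=\begin{pmatrix}-\epsilon K+{\rm O}(\epsilon^2)&\epsilon^2K+{\rm O}(\epsilon^3)\\K+{\rm O}(\epsilon)&-\epsilon K+{\rm O}(\epsilon^2)\end{pmatrix}.
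$$
The action is unchanged on conjugating by ${\rm diag}(1,\epsilon)$, which turns both off diagonal blocks into $\epsilon K+{\rm O}(\epsilon^2)$. Since $M$ is a critical point with Hessian $\cH_{M,M}$,
$$
\cA(\cM-\cN)=2\cA(M)+2\epsilon^2\tr K\Gamma+{\rm O}(\epsilon^3).
$$
By (\ref{must}) and (\ref{strict}), $Y$ is a scalar and $K=0$.

An imaginary scalar can be added to $Z$ without changing the Lagrangian, so we may take $Y=c/2$ with $c$ real. Then
\begin{equation}\label{split}
\cM=M+\begin{pmatrix}c/2&1\\c^2/4&c/2\end{pmatrix}.
\end{equation}
Equation (\ref{mixed}) for $\tau_1$ reads $1=M\Sigma(M+c)$. As $\cT(1)\neq1$, we have $c\ne0$. So $\cM$ is conjugate, by a scalar $2\times 2$ matrix, to ${\rm diag}(M,M_*)$ with $M_*=M+c$. Thus $M_*$ is admissible, and (\ref{point}) holds.

\medskip\noindent
\emph{The kernel is one dimensional.}
We now have $\Sigma^{-1}=M_*M$, and (\ref{F2}) factorizes as
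\begin{equation}\label{fact}
F(T)=W-S(MWM),\qquad T'=\tfrac c2T+MWM,\qquad W:=\cH_{M,M_*}(T)M_* .
\end{equation}
The map $W\mapsto W-S(MWM)$ is the adjoint of $1-\cT$, so $F$ and $\cH_{M,M_*}$ have the same kernel. Let $T_0$ belong to it, with associated matrices $\Gamma$ and $K$, and take $T=1+\epsilon T_0$. Then $T'=cT/2$, and $\cM-\cN$ is conjugate to ${\rm diag}(M,M+c(1-T^*\widetilde\Psi^{-1}T))$. Therefore
$$
\cA(\cM-\cN)=2\cA(M)+\tfrac12c^2\epsilon^4\tr K\Gamma+{\rm O}(\epsilon^5).
$$
By (\ref{must}) and (\ref{strict}), $T_0$ is a scalar.
\end{proof}

\section{Asymptotic form of the density}\label{S4}

We can now prove Theorem \ref{T1}. If $\cV_x$ is nonempty then $\cI$ has a minimum. So by Proposition \ref{key}, $\cV_x$ is empty precisely when there is no admissible solution, and then (\ref{KR}) vanishes. Otherwise $\min\cI=I(x)$, and (\ref{point}) is a bijection between the minima of $\cI$ and the solutions attaining (\ref{rate}).

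By Lemma \ref{L4}(c) and the bound in Proposition \ref{moment}, the part of (\ref{KR}) outside any neighbourhood of the minima is exponentially smaller than $e^{-NI(x)}$. At the minima the limit (\ref{amp}) is strictly positive, by Proposition \ref{key}. Hence
\begin{equation}\label{lap}
\rho_N(x)\sim\frac1{2^{k^2}\pi}\Big(\frac N{2\pi}\Big)^{(d-1)k^2/2}\int\frac{\tr E\Psi}k\Big(\frac{\det\Sigma}{\det\Psi}\Big)^k\frac{(\det M)^{2k}(\detp F)^2}{\det(1-\cT)^2}\,e^{-N\cI}\,d\mu ,
\end{equation}
the integral being over such a neighbourhood.

We use the following standard consequence of the resolution of singularities \cite[Ch.~7]{AGV88}. Let $\cI$ be real analytic, with compact sublevel sets, on a manifold of dimension $D$ with a smooth positive measure $\mu$. Then there are a rational $\alpha\in[0,D/2]$ and an integer $\ell\geq0$ such that, on a compact neighbourhood of the minima, $N^\alpha(\log N)^{-\ell}e^{-N(\cI-\min\cI)}\mu$ converges weakly to a nonzero measure carried by the minima. Applied to (\ref{lap}), this proves (\ref{gen}) with $\gamma=(d-1)k^2/2-\alpha$.

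It remains to compute the contribution of a single minimum. This is the density of those eigenvalues for which $(\psi\psi^*,\psi X_j\psi^*)$ is near the minimum, up to scale. It is thus unaffected by a congruence of the pencil, as is (\ref{kappa}). So again we take $\Psi=1$, $M_*=M+c$ and $\Sigma^{-1}=M_*M$. Write $h=\detp\cH_{M,M_*}$, the null vector being $1$.

Consider first the amplitude. By (\ref{fact}), $F=\mathcal O\cH_{M,M_*}$, where $\det\mathcal O=\det(1-\cT)(\det M_*)^k$. Also
$$
\tr\mathcal O(T)=\tr TM_*(1-M\Sigma M)=c\tr T .
$$
So $\mathcal O$ preserves the traceless matrices and has determinant $\det\mathcal O/c$ on them. Hence $\detp F=h\det\mathcal O/c$, and the factor multiplying $e^{-N\cI}$ in (\ref{lap}) equals
\begin{equation}\label{a1}
\frac{\tr E}k\,\frac{h^2}{c^2(\det\Sigma)^k}.
\end{equation}

Laplace's method for the measure (\ref{mu}) gives the factor $(2\pi/N)^{(d-1)k^2/2}|\mathcal D|^{-1/2}$. Here $\mathcal D$ is the Hessian determinant of the Lagrangian in the variables $\Psi$, $C$ and $2\Psi^{-1}Z$, with $\tr\Psi$ and $\im\tr Z$ held fixed. Passing to the variable $Z$ multiplies it by $2^{2(2k^2-1)}$. The elimination of $C$ has determinant $1$, and that of $H$ has determinant $(\det\Sigma)^{2k}$. Thus
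$$
|\mathcal D|=2^{-2(2k^2-1)}(\det\Sigma)^{-2k}|\mathcal D_1|,
$$
where $\mathcal D_1$ is the determinant of the second variation of $\cA(\cM)$,
$$
\tr\big(\cE\cM^{-1}\cE\cM^{-1}-\cE S(\cE)\big),\qquad\cE=\begin{pmatrix}\delta Z&\delta\Psi\\\delta H&\delta Z^*\end{pmatrix},
$$
in the coordinates $(\delta\Psi,\delta Z,\delta H)$ on the slice $\tr\delta\Psi=\im\tr\delta Z=0$.

Diagonalize the $2\times2$ matrix in (\ref{split}). Relative to the form $\tr\cE^2$, the second variation is then the direct sum of $\cH_{M,M}$, $\cH_{M_*,M_*}$, $\cH_{M,M_*}$ and $\cH_{M_*,M}$. Split $\cE$ into a part with traceless blocks and a part with scalar blocks. On the first part, $\tr\cE^2=2\re\tr(\delta Z)^2+2\tr\delta\Psi\,\delta H$ has determinant of modulus $2^{2(k^2-1)}$. In the second part, the two off diagonal scalars of the new basis are null directions. On the slice this part is $\delta Z=z$, $\delta H=v$ with $z$ and $v$ real, and its diagonal entries in the new basis are $z\pm v/c$. This change of variables has Jacobian $2/|c|$. Therefore
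$$
|\mathcal D_1|=2^{2(k^2-1)}\,\frac4{c^2}\,h^2\,|\det\cH_{M,M}\det\cH_{M_*,M_*}| .
$$

Since $h\ne0$ and $\cH_{M,M}$ is invertible, the same reduction shows that the Hessian of $\cI$ on $\cV_x$ has the same nullity as $\cH_{M_*,M_*}$. When this is zero for all the minima, they are isolated and so finite in number. Combining the above with (\ref{lap}) and (\ref{a1}), each contributes $e^{-NI(x)}$ times
\begin{equation}\label{a2}
\frac1{2\pi}\,\frac{|h|\tr E}{k|c|\,|\det\cH_{M,M}\det\cH_{M_*,M_*}|^{1/2}} .
\end{equation}

Finally, let $P=\partial_x(M^{-1})$. Differentiating (\ref{dyson}) gives $P=E+S(MPM)$. Taking the trace, and using $1-M\Sigma M=cM_*^{-1}$, we get $c\tr PM_*^{-1}=\tr E$. By first order perturbation theory,
$$
\frac\partial{\partial y}\det\cH_{M(y),M_*}\Big|_{y=x}=\frac hk\tr PM_*^{-1}=\frac{h\tr E}{kc}.
$$
So (\ref{a2}) is equal to (\ref{kappa}), and Theorem \ref{T1} is proved. \qed

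\section{The right tail of the largest eigenvalue}\label{S5}

In \cite{Fo12} the passage from the density to the largest eigenvalue rests on the asymptotic independence of outlying eigenvalues. For (\ref{models}) one large deviation of the entries might produce several outliers at once, and to prove Theorem \ref{T2} we must rule this out.

Choose $b$ so that $\PP(\max_j\|X_j\|>b)\le e^{-N(I(x)+1)}$ for $N$ large. On $\{\max_j\|X_j\|\le b+1\}$ the function $\lambda_{\max}$ has a Lipschitz constant independent of $N$. So for each $\delta>0$ there is $r>0$ such that the Euclidean $r$-neighbourhood of $\{\lambda_{\max}>x+\delta,\ \max_j\|X_j\|\le b\}$ lies in $\{\lambda_{\max}>x\}$. The latter event has probability at most $1/2$ for $N$ large. The Gaussian isoperimetric inequality \cite{Bo75} then gives
\begin{equation}\label{iso}
\PP(\lambda_{\max}>x+\delta)\le e^{-Nr^2/2}\,\PP(\lambda_{\max}>x)+e^{-N(I(x)+1)} .
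\end{equation}

Fix a small $\delta$ and put $\nu_N=\int_x^{x+\delta}\rho_N(y)\,dy$. By Section \ref{S2} this is a Laplace integral over $y$ and $\cV_y$ jointly, and the spaces $\cV_y$ depend analytically on $y$. In particular $\nu_N\ge e^{-NI(x)-o(N)}$. From (\ref{iso}) we obtain $\PP(\lambda_{\max}>x)\le(1+o(1))\nu_N$. There are at most $kN$ eigenvalues. So a second use of (\ref{iso}) shows that, for every $\delta'>0$, the mean number exceeding $x+\delta'$ is exponentially smaller than $\nu_N$. Thus $\nu_N$ is asymptotic to the mean number exceeding $x$, and the joint integral concentrates at $y=x$ and at the minima of $\cI$ on $\cV_x$.

At such a minimum, the derivative of the phase in $y$ is that of the Lagrangian (\ref{lag}), namely
$$
2\re\tr EZ-2\tr EM=\tr E(M_*-M).
$$
This is nonzero because $M_*-M$ is definite. It cannot be negative, or the integral would not concentrate at $y=x$. Hence $M_*>M$. Integration over $y$ now divides the integrand of (\ref{lap}) by $N$ times a positive continuous function, equal at the minima to $\tr E(M_*-M)$. This gives the second relation in (\ref{tail}) and the value of $C'$.

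For the first relation, consider the ensemble (\ref{block}) belonging to a point of $\cV_y$ near one of the minima. The number of eigenvalues of $H_N$ in $(x,x+\delta]$ is the difference between the numbers of negative eigenvalues of $L_x$ and of $L_{x+\delta}$. With probability tending to one, $L'$ is invertible throughout this interval, and the difference can be computed from the two Schur complements. For small $\delta$ both are close to $F$, which by Proposition \ref{key} has $k^2-1$ nonzero eigenvalues. So the difference is at most one. By the $L^2$ bound in Proposition \ref{moment}, this remains true with probability tending to one after weighting by $(\detp L_y)^2$. Hence the probability of exactly one eigenvalue in $(x,x+\delta]$ is $(1-o(1))\nu_N$, and Theorem \ref{T2} follows. \qed

\section{A sum of squares}\label{S6}

Let $p=X_1^2+\dots+X_d^2$ with $d\ge2$, so that $\max\sigma=x_+:=(1+\sqrt d)^2$. The pencil has $k=d+1$, $A_0={\rm diag}(x,1,\dots,1)$ and $A_j=-(e_0e_j^T+e_je_0^T)$. It is irreducible at every $x$ by Lemma \ref{atom}, since $\sum_jX_j^2$ is not a product of two linear forms. We have
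$$
S\begin{pmatrix}m&r^T\\w&Q\end{pmatrix}=\begin{pmatrix}\tr Q&w^T\\r&m1_d\end{pmatrix}.
$$
For a complex matrix written in this way, the Dyson equation reduces to
\begin{equation}\label{ex1}
\begin{gathered}
w=\frac{mr}{1-m},\qquad Q=\frac{1+rr^T}{1-m},\qquad(1-2m)r=0,\\
x=\frac1m+\frac d{1-m}+\frac{r^Tr}{(1-m)^2}.
\end{gathered}
\end{equation}

Let $x>x_+$. There are two diagonal solutions $M_\pm$, with
$$
m_\pm=\frac{x+1-d\pm\sqrt{(x-1-d)^2-4d}}{2x}.
$$
Here $M=M_-$, and $M_+$ is admissible. For $x>2d+2$, which is when $m_+>1/2$, there is also a sphere of Hermitian solutions, with $m=1/2$, $r$ real and $4r^Tr=x-2d-2$. The condition that these exceed $M$ reduces to $(d-1)(1-2m_-)>0$, which holds. There are no other Hermitian solutions.

In every case $\cA=xm+d-\log m+d\log(1-m)$. This expression is increasing for $m_-<m<m_+$, so the sphere gives the minimum whenever it exists, and
\begin{equation}\label{ex2}
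I(x)=\int_{x_+}^x\big(\min(m_+(y),\tfrac12)-m_-(y)\big)\,dy .
\end{equation}

For the diagonal solutions put $q_\pm=(1-m_\pm)/m_\pm$, so that $q_+q_-=d$ and $q_++q_-=x-1-d$. Separating the traceless part of $Q$, the pair $(m,\tr Q)$ and the pairs $(r_j,w_j)$ shows that, for $a,b\in\{+,-\}$,
$$
\det\cH_{M_a,M_b}=\big((1-m_a)(1-m_b)\big)^{d^2-1}(q_aq_b-d)(q_aq_b-1)^d .
$$
Substitution in (\ref{kappa}) gives, for $x_+<x<2d+2$,
\begin{equation}\label{ex3}
\rho_N(x)\mathop{\sim}_{N\to\infty}\frac{\sqrt d}{2\pi((x-1-d)^2-4d)}\Big(\frac{(d-1)^2}{x(2d+2-x)}\Big)^{d/2}e^{-NI(x)} .
\end{equation}
The tail probability of the largest eigenvalue is (\ref{ex3}) divided by $N(m_+-m_-)$.

The prefactor diverges at $x=2d+2$. Beyond this point, linearizing (\ref{ex1}) shows that the kernel of $\cH_{M_*,M_*}$ has dimension $d-1$, the dimension of the sphere. The minima of $\cI$ are thus nondegenerate in the normal directions, and
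$$
\rho_N(x)\sim C(x)N^{(d-1)/2}e^{-NI(x)},\qquad x>2d+2 .
$$
So the power of $N$ in (\ref{gen}) cannot be dispensed with.

There are two checks on (\ref{ex3}). The first factor, taken formally at $d=1$, is $1/(2\pi x(x-4))$, the prefactor found in \cite{Fo12} for the Laguerre ensemble with $\beta=2$ and $a=0$. The second factor tends to $1$ as $x\to x_+$. Setting $x=x_++(x_+/Nd^{1/4})^{2/3}s$ in the right hand side then gives, as a density in $s$, the limit $e^{-4s^{3/2}/3}/(8\pi s)$. This is the right tail of the soft edge density for $\beta=2$.

\appendix
\section{Appendix}

Here we construct the pencil of a polynomial and prove Corollary \ref{C3}. The construction is the usual minimal realization (cf.\ \cite{EKN20}). The relation between factorization of a polynomial and reducibility of its pencil goes back to Cohn \cite{Co06}, and is developed in \cite{HKV18}.

Write $p=\sum_wp_ww$, and let $p_1$ be the sum of the terms of degree at most one. On the span of the nonempty words define a Hermitian form by $[v,w]=p_{v^*w}$. Let $\C^{k-1}$ be the quotient by its null space, and let $G$ be the invertible matrix of the form there. Left multiplication by the $j$-th letter is symmetric for the form, so it induces a map $Q_j$ with $GQ_j$ Hermitian. Words of length at least $\deg p$ are null, so $Q=\sum_jQ_jX_j$ is nilpotent. Let $u_j$ be the class of the $j$-th letter, and put $u=\sum_ju_jX_j$. Then $p=p_1+u^*G(1-Q)^{-1}u$, and we define
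\begin{equation}\label{lin}
L_x=\begin{pmatrix}x-p_1&u^*G\\Gu&G(1-Q)\end{pmatrix}.
\end{equation}
The lower right block is always invertible, and its Schur complement is $x-p$.

\begin{lemma}\label{atom}
If $x-p$ is not a product of two nonconstant polynomials, then (\ref{lin}) is irreducible at $x$.
\end{lemma}

\begin{proof}
The free algebra embeds in a skew field, over which a polynomial $r\times r$ matrix is singular only if it is the product of polynomial matrices of sizes $r\times(r-1)$ and $(r-1)\times r$ \cite[Ch.~7]{Co06}. Over this field $L_x^{-1}-b(x-p)^{-1}b^*$ is a polynomial matrix, where $b$ is the column with entries $1$ and $-(1-Q)^{-1}u$. The entries of $b$ have degree less than $\deg p$. They are linearly independent, because the classes of the words span $\C^{k-1}$.

If (\ref{irr}) fails, then $L_x$ is block triangular, with square diagonal blocks, in suitable bases of its domain and range. So $v_1^*L_x^{-1}v_2=0$ for some nonzero $v_1,v_2\in\C^k$. With $b_1=v_1^*b$ and $b_2=b^*v_2$, it follows that $b_3=b_1(x-p)^{-1}b_2$ is a polynomial. The matrix with rows $(x-p,\ b_2)$ and $(b_1,\ b_3)$ is singular, and so is a column times a row. Hence $x-p=f_1f_2$, where $f_1$ is a left factor of $b_2\neq0$ and $f_2$ is a right factor of $b_1\ne0$. Both have degree less than $\deg p$, so neither is constant.
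\end{proof}

Vol\v{c}i\v{c} \cite{Vo20} proved that if $x-p$ is a product of nonconstant polynomials for infinitely many $x$, then $p$ is composite. Together with Lemma \ref{atom} this gives the second statement of Corollary \ref{C3}.

For general $p$, Bergman's theorem \cite{Be69} says that the centralizer of $p$ in the free algebra is $\C[q]$ for some polynomial $q$. The centralizer is closed under the adjoint, so $q^*$ is an affine function of $q$. After an affine change we may take $q=q^*$. Then $p=g(q)$ with $g$ real. Moreover $q$ is not composite, since any polynomial of which it is a function commutes with $p$. Exclude the critical values of $g$, and the images under $g$ of the finitely many points where the pencil of $q$ is reducible. For the remaining $x\notin\sigma$,
$$
\rho_N^{(p)}(x)=\sum_{y\in\mathbb R:\ g(y)=x}\frac{\rho_N^{(q)}(y)}{|g'(y)|},
$$
and each such $y$ lies outside the limiting spectrum of $q$. Theorem \ref{T1} applies to every term, and a finite sum of positive terms of the form (\ref{gen}) is again of that form. \qed

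\end{document}
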